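\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\hK}{\widehat K}
\newcommand{\hV}{\widehat V}

\title{A Curve Whose Double Bounds Less Area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\epsilon>0$ there is a smooth simple closed curve in a
Euclidean space whose double bounds less than $\epsilon$ times the least area
bounded by the curve itself. This answers a question from the 1984 list of open
problems in geometric measure theory. The same happens for combinatorial areas
of words in free abelian groups and in Thompson's group $F$. As a consequence,
Hilbert space contains a mod 2 cycle of finite mass which does not lift to an
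integral current.
\end{abstract}

\maketitle

\section{Areas of loops and of their doubles}

Let $\gamma$ be a closed Lipschitz curve in $\R^N$, and write $k\gamma$ for the
same curve traversed $k$ times. Its \emph{area} $a(\gamma)$ will be the infimum
of the areas of the Lipschitz 2-chains with integer coefficients and boundary
$\gamma$. Thus oriented surfaces of every genus compete, and $a(\gamma)$ is also
the least mass of an integral current bounded by $\gamma$ (see
\cite[\S4.2]{Fed}). Coefficients in $\Z/2$, which admit nonorientable surfaces
too, give a number $a_2(\gamma)\le a(\gamma)$. When $\gamma$ is a polygon,
polyhedral chains give the same infima, as one sees by linear interpolation on
fine subdivisions. For polygons in an arbitrary normed space we use polyhedral
chains and Hausdorff measure as the definition.

There is a combinatorial counterpart. Fix a finite presentation of a group, and
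let $w$ be a word representing the identity. Then $a(w)$ is the least number of
2-cells, counted with multiplicity, in an integral cellular chain of the Cayley
complex bounded by $w$, and $a_2(w)$ is the corresponding number mod 2.

Burillo \cite{Bur} proved that geometric and combinatorial discs lead to
equivalent Dehn functions. A Dehn function, however, records only the hardest
loop of each length. The standard way to bound the area of a given loop from
below is to integrate over it a 1-form, or a 1-cochain, with bounded
differential. Such a bound is linear in the loop, so it cannot exceed
$a(k\gamma)/k$. The strength of the method thus depends on how the area of a
loop compares with the areas of its multiples.

In $\R^3$ one always has $a(k\gamma)=k\,a(\gamma)$, by a theorem of Federer
\cite{Fed74}. In 1963 L.~C. Young \cite{LCY} found a curve on a Klein bottle in
$\R^4$ with $a(2\gamma)<2a(\gamma)$, and Morgan \cite{Mor} and White \cite{Whi}
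gave examples for other multiples. Two questions came out of this work (see
\cite[Problem 1.13]{Bro} and the account in \cite{Liu}). Is the ratio
$k\,a(\gamma)/a(k\gamma)$ bounded? Can a multiple of a curve bound less area
than the curve itself? R.~Young \cite{RY} proved that
\begin{equation}\label{young}
a(\gamma)\le C(N,k)\,a(k\gamma)
\end{equation}
for all closed curves in $\R^N$. Liu \cite{Liu} settled the analogous questions
for homology classes in a closed manifold whose Riemannian metric may be chosen
freely. Li and Manin \cite{LM} constructed groups whose integral and rational
homological Dehn functions differ. To our knowledge, no curve with
$a(2\gamma)<a(\gamma)$ was known in any Euclidean space.

Our main result gives a positive answer to the second question, and shows that
no bound in the first one is independent of the dimension.

\begin{theorem}\label{main}
There is a constant $c>0$ such that, for all sufficiently large $N$, there is a
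smooth simple closed curve $\Gamma$ in $\R^N$ with
$$
a(\Gamma)\ \ge\ a_2(\Gamma)\ \ge\ c\,(\log\log N)\;a(2\Gamma).
$$
In particular, the ratio $a(2\Gamma)/a(\Gamma)$ can be arbitrarily small.
\end{theorem}

The dimensions involved are very large. We do not decide whether
$a(2\gamma)<a(\gamma)$ can happen in $\R^4$, we do not treat odd multiples, and
we do not claim that the order $\log\log N$ is optimal.

R.~Young deduced from his bounds that in $\R^N$ every integral current mod 2 is
the reduction of an integral current, and that a flat chain which vanishes mod 2
is twice a flat chain. The second statement had also been asked about in metric
spaces by Ambrosio and Katz \cite{AKa}, and Li and Manin \cite{LM} asked for
locally highly connected spaces where Young's results fail. Both statements fail
in Hilbert space. Currents there are understood as in \cite{AKi}.

\begin{theorem}\label{infinite}
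\begin{enumerate}
\item A normed space admits a constant $C$ with $a(\gamma)\le C\,a(2\gamma)$ for
all closed polygons $\gamma$ if and only if it has finite dimension.
\item In $\ell^2$ there is a compactly supported integer rectifiable 2-current
$S$ of finite mass with the following properties. Its boundary is a flat limit
of doubles of polygonal cycles, so $S$ is a cycle mod 2. But $\partial(S-2U)$
has infinite mass for every integer rectifiable current $U$ of finite mass.
\end{enumerate}
\end{theorem}

The combinatorial version holds even inside a single group with quadratic Dehn
function.

\begin{theorem}\label{groups}
\begin{enumerate}
\item There is $c>0$ such that, for all sufficiently large $N$, the standard
presentation of $\Z^N$ has a word $w$ with $a_2(w)>0$ and
$a_2(w)\ge c\sqrt{\log N}\,a(w^2)$.
\item For every finite presentation of Thompson's group $F$ and every
$\epsilon>0$, there is a word $w$ with $a(w^2)<\epsilon\,a_2(w)$.
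\end{enumerate}
\end{theorem}

As in L.~C. Young's example, the curve lies on a closed nonorientable surface,
and its double bounds that surface cut open. Our surface has no short essential
loops, and every curve homologous to ours has length comparable to the area of
the whole surface. We embed the surface so that, over a long range of scales,
Euclidean distance is at least a multiple of the square root of intrinsic
distance. Any filling of the curve must then spend a definite fraction of the
area of the surface at each of these scales.

The difficulty is that the first two properties come from expanders, which admit
no such embedding. We therefore pass to the mod 3 homology cover. That homology
covers of \emph{graphs} embed well was discovered by Arzhantseva, Guentner and
\v Spakula \cite{AGS}; see also Ostrovskii \cite{Ost} and Khukhro \cite{Khu}.
Their coordinates come from single edges, which are not cocycles on a surface.
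Ours come from long closed walks in the dual graph.

\section{Technical Lemmas}

We write $A\lesssim B$ for $A\le CB$. Constants are universal unless we say
otherwise. By John's theorem, every normed plane is $\sqrt2$-bilipschitz to the
Euclidean plane. Hence, in any normed space, a closed polygon of length $\ell$
bounds a cone of area $\lesssim\ell^2$. Also, for an affine 1-Lipschitz function
on a triangle, the integral of the lengths of the level sets is $\lesssim$ the
area of the triangle.

The first lemma provides all our lower bounds on area. It combines slicing with
a nearest vertex projection, in the manner of Gromov's estimates for the filling
radius \cite{Gro}.

\begin{lemma}[Slicing Lemma]\label{slice}
Let $Y$ be a finite connected 2-complex in which every edge loop of length at
most $g$ is null-homotopic, and let $d$ be the path metric on its vertices. Let
$T$ be a 1-cycle such that every cellular mod 2 cycle homologous to $T$ has at
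least $m$ edges. Let $\alpha\in\{\frac12,1\}$ and $\kappa>0$. Let $\Phi$ map the
vertices of $Y$ to a normed space, sending adjacent vertices to points at
distance at most 1, and suppose that
$$
\|\Phi v-\Phi v'\|\ge\kappa\min(d(v,v'),g)^\alpha\qquad\text{for all }v,v'.
$$
Extend $\Phi$ linearly over the edges. If $g$ is large in terms of $\kappa$,
then
$$
a_2(\Phi T)\gtrsim m\log g\quad\text{if }\alpha=\tfrac12,\qquad\qquad
a_2(\Phi T)\gtrsim mg\quad\text{if }\alpha=1,
$$
with constants depending only on $\kappa$.
\end{lemma}

\begin{proof}
Let $U$ be a polyhedral mod 2 chain with boundary $\Phi T$. We may work in the
finite-dimensional span of $U$ and of the image of $\Phi$. After halving
$\kappa$ and decreasing the norm by at most a factor 2, we may assume that the
norm is polyhedral. Then the distance $u$ to the finite set $\Phi(Y^{(0)})$ is
piecewise linear. Subdivide $U$ so that $u$ is affine on each triangle. Take
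$$
1\le\rho\le R=\tfrac\kappa3\,(g/3)^\alpha,
$$
with $\rho$ not a value of $u$ at a vertex of $U$. The set
$\Omega=\{u\le\rho\}$ contains $\Phi T$, and the part of $U$ in $\Omega$ is a
homology from $\Phi T$ to a polygonal cycle $Z$ in $\{u=\rho\}$. If $\ell(\rho)$
is the length of $Z$, then $\int_1^R\ell(\rho)\,d\rho\lesssim\text{area}(U)$.

For $z\in\Omega$ choose a vertex $r(z)$ with $\Phi r(z)$ nearest to $z$. Since
$\Phi$ is injective on vertices, $r(\Phi v)=v$. If $\|z-z'\|\le\rho$, then
$\|\Phi r(z)-\Phi r(z')\|\le3\rho$, and so
$$
d(r(z),r(z'))\le D=(3\rho/\kappa)^{1/\alpha}\le g/3.
$$
To a singular 1-simplex in $\Omega$ of diameter at most $\rho$, with endpoints
$z$ and $z'$, assign a shortest edge path from $r(z)$ to $r(z')$. The boundary
of a singular 2-simplex of diameter at most $\rho$ goes to a loop of length at
most $3D\le g$, which is null-homotopic. Homology can be computed with small
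simplices, so we obtain a homomorphism $H_1(\Omega;\Z/2)\to H_1(Y;\Z/2)$. It
sends $[\Phi T]$ to $[T]$.

The cycle $Z$ is a sum of closed polygons. Those of length at most $\rho$ are
sent to zero. One of length $\lambda>\rho$ can be divided into at most
$2\lambda/\rho$ arcs of length at most $\rho$. So $[T]$ is represented by a
cycle with at most $2D\ell(\rho)/\rho$ edges. It follows that
$\ell(\rho)\gtrsim m\rho^{1-1/\alpha}$, and we integrate from 1 to $R$.
\end{proof}

The second lemma says that two spectral properties of an expander survive
twisting by cube roots of unity. Its second part is a rounding argument of the
kind used for unique games on expanders \cite{UG}.

Let $\Delta$ be a 12-regular graph on a set $Q$ of $V$ vertices, with no loops
but possibly with multiple edges. We write $e=xy$ when the edge $e$ joins $x$
and $y$. Let $\omega=e^{2\pi i/3}$. For a function $\xi$ from the edges to
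$\Z/3$, define a symmetric complex matrix
$$
M_\xi(x,y)=\frac1{12}\sum_{e=xy}\omega^{\xi(e)}.
$$
Let $|\xi|$ be the least size of the support of $e\mapsto\xi(e)+f(x)+f(y)$, over
all $f:Q\to\Z/3$. Norms of functions on $Q$ are $\ell^2$ norms, and $\|M_\xi\|$
is the operator norm.

\begin{lemma}\label{cube}
Suppose that $M_0$ has norm at most $9/10$ on the functions with sum zero.
\begin{enumerate}
\item For every $f:Q\to\C$ and all choices of cube roots of unity
$\zeta_e,\zeta_e'$,
$$
\sum_{e=xy}|\zeta_ef(x)+\zeta'_ef(y)|^2\ge\tfrac18\|f\|^2,
$$
where each edge is counted once.
\item There is a universal $c_0>0$ such that $\|M_\xi\|\le1-c_0|\xi|/V$ for all
$\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(re^{i\theta})=re^{3i\theta}$. This map of $\C$ is 3-Lipschitz,
preserves moduli, and satisfies $\psi(\omega z)=\psi(z)$ and
$\psi(-z)=-\psi(z)$.

For (1), put $k=\psi\circ f$. The sum is at least
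$$
\frac19\sum_{e=xy}|k(x)+k(y)|^2=\frac{12}9\langle k+M_0k,k\rangle
\ge\frac{12}{90}\|k\|^2\ge\frac18\|f\|^2.
$$

For (2), choose $h_+,h_-:Q\to\C$ with $\|h_\pm\|^2=V$ and
$\langle M_\xi h_-,h_+\rangle=\|M_\xi\|V$. Summing over the $12V$ oriented
edges, we have
$$
E:=\sum|h_+(x)-\omega^{\xi(e)}h_-(y)|^2=24V(1-\|M_\xi\|).
$$
We must show that $|\xi|\lesssim E$. Write $k_\pm=\psi\circ h_\pm=\mu_\pm+k'_\pm$,
with $\mu_\pm$ constant and $k'_\pm$ of sum zero. Then
$$
9E\ge\sum|k_+(x)-k_-(y)|^2\ge12V|\mu_+-\mu_-|^2
+\tfrac{12}{10}\bigl(\|k'_+\|^2+\|k'_-\|^2\bigr).
$$
So $\|k_\pm-\mu\|^2\lesssim E$, where $\mu=\mu_+$. Since $\|k_+\|^2=V$, either
$E\gtrsim V$, in which case we are done because $|\xi|\le6V$, or
$|\mu|\ge\frac12$. In the second case, multiply $h_+$ and $h_-$ by a common unit
scalar to make $\mu$ real and positive.

Call $z\in\C$ good if $|\psi(z)-\mu|\le\frac14$. A good number has modulus at
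least $\frac14$, and makes an angle at most $\pi/18$ with a cube root of unity.
All but $O(E)$ of the values $h_\pm(x)$ are good. Let $\omega^{\beta_\pm(x)}$ be
a cube root of unity nearest to $h_\pm(x)$. If $h_+(x)$ and $h_-(y)$ are good
and $\beta_+(x)\ne\xi(e)+\beta_-(y)$, then the oriented edge from $x$ to $y$
contributes at least $\frac1{16}$ to $E$. Therefore all but $O(E)$ edges $e=xy$
satisfy both
$$
\beta_+(x)=\xi(e)+\beta_-(y)\qquad\text{and}\qquad\beta_+(y)=\xi(e)+\beta_-(x).
$$
Put $f=\beta_+-\beta_-$. Adding the two equations gives $f(x)+f(y)=2\xi(e)$, so
$\xi(e)+f(x)+f(y)=0$ on these edges.
\end{proof}

The third lemma is Baumslag's argument \cite{Bau} that doubles of free groups
are residually free, with the lengths recorded. Let
$$
\Pi=\langle b_1,\dots,b_6\mid b_1^2b_2^2\cdots b_6^2\rangle,
$$
and let $F_3$ be its free subgroup on $b_1,b_2,b_3$.

\begin{lemma}\label{baum}
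For every integer $g\ge4$ there is a retraction $\varphi:\Pi\to F_3$ which sends
each nontrivial element of length at most $g$ to a nontrivial element of length
at most $13g^2$.
\end{lemma}

\begin{proof}
Let $u=b_1^2b_2^2b_3^2$, and define $\varphi(b_{7-i})=u^gb_i^{-1}u^{-g}$ for
$i=1,2,3$. This respects the relator, and the upper bound on the length is
clear.

The group $\Pi$ is the amalgam of $F_3$ and $\langle b_4,b_5,b_6\rangle$ along
$\langle u\rangle$, and $\varphi$ is injective on both factors. Write the given
element as a product of $k$ syllables from the factors, of total length at most
$g$, with $k$ minimal. We may assume that $k\ge2$. Powers of $u$ have the same
length in both factors, so by minimality no syllable lies in $\langle u\rangle$.
The image is therefore
$$
y_1u^{\pm g}y_2u^{\pm g}\cdots u^{\pm g}y_k,\qquad
y_j\in F_3\setminus\langle u\rangle,\quad|y_j|\le g,
$$
possibly with a further $u^{\pm g}$ at either end.

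In the reduction of $u^{\pm g}y_ju^{\pm g}$, fewer than $g+6$ letters of each
power cancel. Indeed, otherwise six letters of one power cancel against the
other power. Then the axes of $u$ and $y_juy_j^{-1}$ in the Cayley tree share a
segment of length 6. As $u$ is a positive word of length 6, the two elements
take the first vertex of this segment to the last one. They are thus equal, and
$y_j\in\langle u\rangle$ because $u$ is not a proper power. This is a
contradiction. Since $6g>2(g+6)$, the middle of every power survives in the
whole product.
\end{proof}

\section{Construction of a nonorientable surface}

We use the following theorem of Lubotzky, Phillips and Sarnak \cite{LPS}. For
every sufficiently large prime $q\equiv1\pmod{20}$, the group
$Q=\mathrm{PSL}_2(\mathbb F_q)$ has three generators which satisfy no nontrivial
relation of length less than $2\log_5q$, and such that the adjacency operator of
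the 6-regular Cayley graph has norm at most $2\sqrt5$ on the functions with sum
zero.

In $\Pi$ put $t_i=b_1^2\cdots b_{i-1}^2$ and $s_i=t_ib_it_i^{-1}$, for
$i=1,\dots,6$. Then $s_1,s_2,s_3$ is a basis of $F_3$. Send it to the three
generators of $Q$, and compose with $\varphi$ to get a surjection $\Pi\to Q$.
Fix a large integer $g$. By Lemma \ref{baum} and the prime number theorem for
progressions, we can choose $q$ so that $V=|Q|$ satisfies
\begin{equation}\label{size}
g^2\lesssim\log V\lesssim g^2
\end{equation}
and no nontrivial element of $\Pi$ of length at most $g$ dies in $Q$.

Let $K$ be the corresponding cover of the presentation complex of $\Pi$. It is a
closed surface in which every edge loop of length at most $g$ is null-homotopic.
Its vertices are the elements $x\in Q$, its edges $(x,i)$ go from $x$ to $xb_i$,
and its faces $\sigma_x$ are 12-gons with
$$
\partial\sigma_x=\sum_{i=1}^6\bigl[(xt_i,i)+(xs_it_i,i)\bigr].
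$$
So the edge $(xs_it_i,i)$ lies on exactly the two faces $\sigma_x$ and
$\sigma_{xs_i}$, with coefficient $+1$ in both. The dual graph $\Delta$ is the
Cayley graph of $Q$ for $s_1,\dots,s_6$. We identify its edges with those of
$K$. For a 2-chain $f=\sum f(x)\sigma_x$ we then have
\begin{equation}\label{bdry}
(\partial f)(e)=f(x)+f(y)\qquad\text{when }e=xy\text{ in }\Delta.
\end{equation}
The graph $\Delta$ has no loops. It satisfies the hypothesis of Lemma
\ref{cube}, because $(2\sqrt5+6)/12<9/10$.

Let $\hK\to K$ be the regular cover with deck group $H=H_1(K;\Z/3)$. It has
$\hV=V|H|$ vertices, $6\hV$ edges and $\hV$ faces, and its edge loops of length
at most $g$ are again null-homotopic. Let $T$ be the sum of all its oriented
edges. Six edges enter and six leave each vertex, so $T$ is a single closed edge
path, an Euler circuit. By \eqref{bdry},
\begin{equation}\label{double}
2T=\partial(\text{sum of all the faces of }\hK).
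\end{equation}

\begin{proposition}\label{long}
Every cellular mod 2 cycle in $\hK$ homologous to $T$ has at least $\hV/32$
edges.
\end{proposition}

\begin{proof}
We first show that $\|\partial f\|^2\ge\frac18\|f\|^2$ for every complex 2-chain
$f$ on $\hK$. The chain groups split orthogonally according to the characters of
$H$, and $\partial$ respects the splitting. So we may assume that $f$ transforms
by one character, whose values are cube roots of unity. Choose a lift of each
face of $K$, and let $f_0:Q\to\C$ give the values of $f$ on these lifts. Then
$\|f\|^2=|H|\,\|f_0\|^2$. On all $|H|$ lifts of an edge $e=xy$, the modulus of
$\partial f$ is $|\zeta_ef_0(x)+\zeta'_ef_0(y)|$ for some cube roots of unity
$\zeta_e,\zeta'_e$. The inequality follows from Lemma \ref{cube}(1).

Now let $U$ be a mod 2 cellular 2-chain. The cycle $T+\partial U$ consists of
the edges whose two faces have the same coefficient in $U$. For $f=(-1)^U$ we
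have $|\partial f|=2$ on these edges and $\partial f=0$ on the others. If there
are $n$ of them, then $4n\ge\hV/8$.
\end{proof}

\section{Construction of the embedding}

Let $d$ be the path metric on the vertices of $\hK$, and let $d_1$ be the
Hamming metric on $\{0,1\}^N$.

\begin{proposition}\label{embed}
There is a universal $\kappa>0$ with the following property. For every large $g$
there are an integer $N$ with $\log N\lesssim g^2$, a number $\Lambda>0$, and a
map $\Phi$ from the vertices of $\hK$ to $\{0,1\}^N$ such that
$$
\kappa\Lambda\min(d(v,v'),g)\le d_1(\Phi v,\Phi v')\le\Lambda\,d(v,v').
$$
\end{proposition}

\begin{proof}
Fix a base vertex of $\hK$. Given a vertex $v$, join the base vertex to it by an
edge path, and project the path to $K$. This gives a 1-chain $\xi_v$ with
coefficients in $\Z/3$, well defined modulo boundaries. By \eqref{bdry}, the
number $|\xi|$ of Section 2 is the least number of edges in a chain which
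differs from $\xi$ by a boundary. We claim that
\begin{equation}\label{dist}
|\xi_{v'}-\xi_v|\ge\min(d(v,v'),g).
\end{equation}
Suppose that $\xi_{v'}-\xi_v$ differs by a boundary from a chain $\xi$ with
$n<g$ edges. We have $\partial\xi=x'-x$, where $x$ and $x'$ are the projections
of $v$ and $v'$. So the support of $\xi$ contains a simple path $\pi$ from $x$
to $x'$, which we take to be trivial if $x=x'$. The cycle $\xi-\pi$ is a
combination of simple loops of length less than $g$, hence a boundary. Therefore
the lift of $\pi$ at $v$ ends at $v'$, and $d(v,v')\le n$. This proves
\eqref{dist}.

Let $L$ be the least even integer with $(9/10)^L\le V^{-2}$, so that $L$ is
comparable to $\log V$. Let $\mathcal W$ be the set of closed walks of length
$2L$ in $\Delta$, each with a marked starting point. For a walk $p$ with
successive edges $e_1,\dots,e_{2L}$, put
$$
\eta_p(\xi)=\xi(e_1)-\xi(e_2)+\dots+\xi(e_{2L-1})-\xi(e_{2L})\in\Z/3.
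$$
By \eqref{bdry} this sum telescopes to zero when $\xi$ is a boundary. Let
$N=3|\mathcal W|$. For each $p\in\mathcal W$ and $j\in\Z/3$, let $\Phi v$ have a
coordinate equal to 1 if $\eta_p(\xi_v)=j$, and equal to 0 otherwise. With
$\xi=\xi_{v'}-\xi_v$ we get
\begin{equation}\label{ham}
d_1(\Phi v,\Phi v')=2\,\#\{p\in\mathcal W:\eta_p(\xi)\ne0\}.
\end{equation}

We count these walks by means of the traces
$\tau_l(\xi)=\operatorname{tr}(M_\xi M_\xi^*)^l$. Since $M_\xi^*$ is the complex
conjugate of $M_\xi$, expanding the trace gives
$$
\tau_L(\xi)=12^{-2L}\sum_{p\in\mathcal W}\omega^{\eta_p(\xi)}.
$$
The same expansion for any $l$ shows that $\tau_l(\xi)\le\tau_l(0)$. The
spectral hypothesis and the choice of $L$ give
$$
1\le\tau_L(0)\le\tau_{L/2}(0)\le1+V(9/10)^L\le1+1/V.
$$
In particular $|\mathcal W|\le2\cdot12^{2L}$, and $\log N\lesssim g^2$ by
\eqref{size}.

The $Q$-orbit of an edge of $\Delta$ has $V$ elements, which are traversed
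equally often by the walks in $\mathcal W$. So a given edge lies on at most
$2L|\mathcal W|/V$ walks. By \eqref{ham}, adjacent vertices of $\hK$ have images
at distance at most
$$
\Lambda:=8L\,12^{2L}/V.
$$
This gives the upper bound.

For the lower bound, take real parts in the formula for $\tau_L(\xi)$. Since
$\operatorname{Re}\omega=-\frac12$, equation \eqref{ham} becomes
$$
d_1(\Phi v,\Phi v')=\tfrac43\,12^{2L}\bigl(\tau_L(0)-\tau_L(\xi)\bigr).
$$
Let $v\ne v'$ and $n=\min(d(v,v'),g)$. The trace $\tau_l(\xi)$ is the sum of the
$2l$-th powers of the singular values of $M_\xi$. Hence, by Lemma \ref{cube}(2)
and \eqref{dist},
$$
\tau_L(\xi)\le\|M_\xi\|^L\,\tau_{L/2}(\xi)\le e^{-c_0Ln/V}(1+1/V).
$$
For large $g$ we have $c_0L\ge4$ and $c_0Lg\le V$, by \eqref{size}. Therefore
$$
\tau_L(0)-\tau_L(\xi)\ge\frac{c_0Ln}{2V}-\frac1V\ge\frac{c_0Ln}{4V},
$$
and the lower bound holds with $\kappa=c_0/24$.
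\end{proof}

By adding zero coordinates, we can use the proposition for any given large $N$,
with $g\gtrsim\sqrt{\log N}$.

\section{Proof of the geometric inequalities}

\begin{proof}[Proof of Theorem \ref{main}]
On $\{0,1\}^N$ the Euclidean distance is the square root of $d_1$. So the map
$\Phi/\sqrt\Lambda$ into $\R^N$ satisfies the hypotheses of the Slicing Lemma,
with $\alpha=\frac12$ and the constant $\sqrt\kappa$. Let $P$ be the image of
$T$, a closed polygon. By Proposition \ref{long},
\begin{equation}\label{lower}
a_2(P)\gtrsim\hV\log g.
\end{equation}
The boundary of each face of $\hK$ goes to a polygon of length at most 12. Fill
it by a cone from one of its vertices. By \eqref{double}, the sum $S$ of these
cones satisfies
\begin{equation}\label{upper}
\partial S=2P,\qquad\text{area}(S)\lesssim\hV.
\end{equation}
Hence $a_2(P)\gtrsim(\log g)\,a(2P)\gtrsim(\log\log N)\,a(2P)$.

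Finally, since $N\ge3$, we can smooth and perturb $P$ to a smooth simple closed
curve $\Gamma$, through a homotopy of area less than 1. This changes $a_2(P)$ by
at most 1 and $a(2P)$ by at most 2, so the bounds \eqref{lower} and
\eqref{upper} persist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
In finite dimensions all norms are equivalent, so the inequality in (1) is
R.~Young's theorem \eqref{young}. Let $X$ have infinite dimension. By
Dvoretzky's theorem \cite{Dvo}, for each $N$ there is a linear map
$J:\R^N\to X$ with $\frac12|z|\le\|Jz\|\le|z|$. The Slicing Lemma applies to
$J\Phi/\sqrt\Lambda$, and it bounds all polyhedral fillings in $X$, not only
those in $J(\R^N)$. So \eqref{lower} and \eqref{upper} hold for $JP$, with $g$
as large as we wish. This proves (1).

For (2), note that the support of $S$ in \eqref{upper} has diameter at most
$\sqrt{\hV}$, because $d\le\hV$. Write $\ell^2$ as an orthogonal sum of
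Euclidean spaces $E_i$ of rapidly growing dimensions. In $E_i$ place a copy of
$S$ for a value $g=g_i$, translated to pass through the origin and scaled by
$2^{-i}/\sqrt{\hV}$. If $g_i$ is large enough, we obtain chains $S_i$ and
polygons $P_i$ within distance $2^{-i}$ of the origin, such that
$$
\partial S_i=2P_i,\qquad\text{area}(S_i)\lesssim4^{-i},\qquad a(P_i)\ge i.
$$
Now let $S=\sum_iS_i$. This current is integer rectifiable, with finite mass and
compact support. Its boundary is the flat limit of the cycles
$2(P_1+\dots+P_n)$.

Suppose that $U$ is integer rectifiable and that both $U$ and
$B=\partial(S-2U)$ have finite mass. Let $\pi_i$ be the nearest point projection
of $\ell^2$ onto the closed unit ball of $E_i$. It is 1-Lipschitz, fixes $S_i$,
and sends the other $S_j$ to the origin. Thus
$$
R_i:=P_i-\partial(\pi_{i\#}U)=\tfrac12\pi_{i\#}B
$$
has finite mass. By the boundary rectifiability theorem \cite[4.2.16]{Fed},
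$\pi_{i\#}U$ is an integral current and $R_i$ is an integral cycle. Adding to
$\pi_{i\#}U$ the cone over $R_i$ from the origin gives an integral filling of
$P_i$. So $i\le a(P_i)\lesssim\text{mass}(U)+\text{mass}(B)$ for all $i$, which
is impossible.
\end{proof}

\section{Combinatorial areas}

In a group we can use the Hamming metric itself in place of its square root.
This accounts for the larger ratio in Theorem \ref{groups}.

\begin{proposition}\label{comb}
Let $G$ be given by a finite presentation with relators of length at most $r$
and Dehn function at most $Bn^2$. Suppose that there are a map
$\iota:\{0,1\}^N\to G$ and a number $M>0$ with
$$
\frac MB\,d_1(z,z')\le d_G(\iota z,\iota z')\le M\,d_1(z,z').
$$
If $N$ is large in terms of $r$ and $B$, then some word $w$ representing the
identity has $a_2(w)>0$ and $a_2(w)\gtrsim\sqrt{\log N}\,a(w^2)$. The constant
depends only on $r$ and $B$.
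\end{proposition}

\begin{proof}
Take $\hK$ and $\Phi$ with $g\gtrsim\sqrt{\log N}$, and put $s=M\Lambda$. Extend
$\iota\Phi$ by sending each edge of $\hK$ to a geodesic in the Cayley graph,
which has length at most $s$. Let $w$ be the word read along the image of $T$.
The boundary of each face goes to a loop of length at most $12s$, so
\eqref{double} gives
$$
a(w^2)\le144Bs^2\hV.
$$

Define a map from $G$ to a finite-dimensional $\ell^\infty$ space by
$$
\Psi(x)=\bigl(d_G(x,\iota\Phi v)/s\bigr)_v,
$$
where $v$ runs over the vertices of $\hK$, and extend it linearly over the edges
of the Cayley graph. It is $1/s$-Lipschitz, and it divides the distances between
the points $\iota\Phi v$ exactly by $s$. So the Slicing Lemma applies to the
vertex map $\Psi\iota\Phi$, with $\alpha=1$ and the constant $\kappa/B$. The
polygon $P$ obtained from $T$ by joining the images of the vertices with
segments therefore has $a_2(P)\gtrsim g\hV$.

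Each of the $6\hV$ sides of $P$ is replaced in $\Psi(w)$ by a polygonal path of
length at most 1. So $P$ and $\Psi(w)$ cobound a chain of area $\lesssim\hV$.
The boundary of each 2-cell of the Cayley complex goes to a polygon bounding
area $\lesssim(r/s)^2$. It follows that
$$
g\hV\lesssim a_2(P)\lesssim(r/s)^2a_2(w)+\hV.
$$
For large $g$ this gives $a_2(w)\gtrsim gs^2\hV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
For $\Z^N$ take $r=4$, $B=M=1$, and let $\iota$ be the inclusion.

The Dehn function of $F$ is quadratic, by Guba \cite{Gub}. By Burillo, Cleary
and Stein \cite{BCS}, the word length of a nontrivial element of $F$ is
comparable to the number of carets in either tree of its reduced diagram. Let
$N$ be a power of 2, and divide $[0,1]$ into $N$ equal intervals. Let $f_j$ be
the rescaled copy of $x_0^N$ supported in the $j$-th interval, where $x_0$ is
the usual first generator. Put $\iota(z)=\prod_jf_j^{z_j}$.

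The reduced diagram of $x_0^{\pm N}$ has $N+1$ carets in each tree. If
$d_1(z,z')=n\ge1$, a diagram for $\iota(z)^{-1}\iota(z')$ is obtained by
attaching $n$ such diagrams to leaves of a tree with $N-1$ carets. None of the
attached carets can be cancelled. So the reduced diagram has between $(N+1)n$
and $(N+1)n+N-1$ carets, and $d_F(\iota z,\iota z')$ is comparable to
$N\,d_1(z,z')$. Proposition \ref{comb} thus applies with $r$ and $B$ independent
of $N$, and we let $N$ tend to infinity.
\end{proof}

\end{document}
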